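\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dgrad}{\bar\nabla}
\newcommand{\lgrad}{\widetilde\nabla}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\CE}{\mathcal{CRE}}
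\newcommand{\Up}{\Upsilon}

\title[Gradient flows for singular collision kernels]{The Boltzmann and Landau equations as gradient flows for singular collision kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the H-solutions of the spatially homogeneous Boltzmann equation as the curves of steepest descent of the entropy. The result holds for all kernels $|v-v_*|^\gamma b(\theta)$ with $\gamma\geq-4$ and finite momentum transfer, with or without angular cutoff, and among all curves of finite energy. We prove the same for the Landau equation, including the Coulomb case. In particular, every H-solution of either equation satisfies the H-theorem with equality.
\end{abstract}

\maketitle

\section{Introduction}

The H-theorem says that the entropy of a dilute gas decreases. Erbar \cite{Erb} proved that in the spatially homogeneous case it does so at the fastest rate allowed by a geometry built from binary collisions, and that this property singles out the solutions of the Boltzmann equation. His theorem concerns model kernels comparable to $(1+|v-v_*|^2)^{\gamma/2}$ with $\gamma\leq1$, and curves with a moment of order $2+\max(\gamma,0)$. The kernels of physics are not of this type. They vanish or blow up at zero relative velocity, and for long-range forces they are not integrable in the deviation angle. For very soft potentials, moreover, the available global theory for data of finite energy and entropy is that of Villani's H-solutions \cite{Vil98}, whose construction yields only an entropy \emph{inequality}.

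Here we prove the variational characterization for hard spheres, for all inverse power laws and for the Landau equation with Coulomb interaction. No $L^p$ bound and no moment beyond the energy is assumed. It follows that the entropy inequality for H-solutions is always an identity.

\subsection{Homogeneous Boltzmann equation and variational characterization}

Let $d\geq2$. For a pair of velocities $X=(v,v_*)$ we use the coordinates $w=v+v_*$ and $z=v-v_*=rk$, where $r=|z|$. A collision with parameter $\sigma\in S^{d-1}$ replaces $z$ by $z'=r\sigma$, so the outgoing pair $X'=(v',v'_*)$ is
\[
v'=\tfrac12(w+z')\;,\qquad v'_*=\tfrac12(w-z')\;.
\]
Let $\theta$ be the angle between $k$ and $\sigma$. Changing the sign of $\sigma$ only exchanges $v'$ and $v'_*$, so as usual we restrict to $\theta\leq\pi/2$. We put
\[
\Omega=\{\xi=(v,v_*,\sigma):r>0,\ 0<\theta\leq\pi/2\}\;,\qquad \dd\xi=\dd v\dd v_*\dd\sigma\;,
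\]
where $\dd\sigma$ is the uniform probability measure. All integrals in $\sigma$ are over $\theta\le\pi/2$ unless stated otherwise. The measure $\dd\xi$ is invariant under
\begin{equation}\label{eq:sym}
(w,r,k,\sigma)\mapsto(w,r,\sigma,k)\qquad\text{and}\qquad(w,r,k,\sigma)\mapsto(w,r,-k,-\sigma)\;.
\end{equation}
We write $F=f(v)f(v_*)$, $F'=f(v')f(v'_*)$ and $\dgrad\phi=\phi(v')+\phi(v'_*)-\phi(v)-\phi(v_*)$. The Boltzmann equation is
\[
\partial_tf(v)=\int(F'-F)B\dd v_*\dd\sigma\;.
\]

\begin{assumption}\label{ass:B}
The kernel $B=B(z,\sigma)$ is Borel and invariant under \eqref{eq:sym}. There are $c_B\geq1$, $\gamma_0\geq-4$, $\gamma\in\R$ and a Borel function $b\geq0$ with $0<\int\theta^2b(\theta)\dd\sigma<\infty$ such that
\[
c_B^{-1}\Phi(r)b(\theta)\leq B\leq c_B\Phi(r)b(\theta)\;,\qquad
\Phi(r):=\begin{cases}r^{\gamma_0}\;,&r\leq1\;,\\ r^{\gamma}\;,&r\geq1\;.\end{cases}
\]
\end{assumption}

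In dimension three, hard spheres correspond to $\gamma_0=\gamma=1$ and $b=1$. Inverse power laws correspond to $\gamma_0=\gamma=1-4s$ and $b=\theta^{-2-2s}$, $0<s<1$. In the present parametrization, the kernels of \cite{Erb} have $\gamma_0=0$, $\gamma\leq1$ and $b=\theta^{2-d}$.

The entropy, its dissipation and the moments of a probability density $f$ are
\[
\cH(f)=\int f\log f\;,\qquad D(f)=\frac14\int_\Omega(F'-F)\log\frac{F'}{F}\,B\dd\xi\;,\qquad\cE_p(f)=\int|v|^pf\;.
\]
By a \emph{curve of finite energy} we mean a weakly continuous curve $(f_t)_{t\in[0,T]}$ of probability densities with $\cE_2(f_t)<\infty$ for each $t$ and $\int_0^T\cE_2(f_t)\dd t<\infty$. Following \cite{Erb}, we measure its speed through the \emph{collision rate equation}
\begin{equation}\label{eq:cre}
\int\phi f_t-\int\phi f_s=\frac14\int_s^t\!\!\int_\Omega\dgrad\phi\,U_\tau\dd\xi\dd\tau\;,\qquad\phi\in C_c^\infty(\R^d)\;,\quad 0\le s\le t\le T\;.
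\end{equation}
With the logarithmic mean $\Lambda(s,t)=(s-t)/(\log s-\log t)$, the \emph{action} of the curve is
\[
\cA_T(f)=\inf\left\{\frac14\int_0^T\!\!\int_\Omega\frac{|U_t|^2}{\Lambda(F_t,F_t')B}\dd\xi\dd t\ :\ U\text{ satisfies \eqref{eq:cre}}\right\}\;.
\]
A curve of finite energy is an \emph{H-solution} if $\int_0^TD(f_t)\dd t<\infty$ and \eqref{eq:cre} holds with $U=B(F-F')$. We do not require conservation of energy or any monotonicity of the entropy, so this class contains the H-solutions of \cite{Vil98}.

\begin{theorem}\label{thm:main}
Let $B$ satisfy Assumption \ref{ass:B}. Every curve of finite energy with $\cH(f_0)<\infty$ satisfies
\[
J_T(f):=\cH(f_T)-\cH(f_0)+\frac12\int_0^TD(f_t)\dd t+\frac12\cA_T(f)\geq0\;,
\]
and $J_T(f)=0$ holds exactly when $(f_t)$ is an H-solution.
\end{theorem}

\begin{corollary}\label{cor:H}
Under Assumption \ref{ass:B}, every H-solution with $\cH(f_0)<\infty$ satisfies
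\begin{equation}\label{eq:H}
\cH(f_t)+\int_s^tD(f_\tau)\dd\tau=\cH(f_s)\qquad\text{for all }0\leq s\leq t\leq T\;.
\end{equation}
\end{corollary}

Theorem \ref{thm:gen} below extends Theorem \ref{thm:main} to all the generalized gradient structures considered in \cite{Erb}, among them the $\cosh$ structure of large deviation theory.

These results rest on a chain rule for the entropy. We obtain it by differentiating $\cH(P_\delta f_t)$, where $P_\delta$ is a Gaussian convolution at scale $\delta$. The proof in \cite{Erb} also convolves $U$, and it needs both $B$ and $1/B$ to be controlled under convolution. This fails for $r^\gamma$ whenever $\gamma\neq0$. We leave $U$ untouched and instead bound $\dgrad P_\delta\log P_\delta f$ by the dissipation of $f$, uniformly in $\delta$. For $r\geq\delta$ we use a coupling of the noises on $X$ and $X'$ that preserves the angle $\theta$, so that $b$ is never differentiated or convolved. For $r<\delta$ the exchange symmetry of the two particles gives a factor $(r/\delta)^2$, whose square absorbs the singularity $r^{\gamma_0}$. The moments needed to treat large velocities are deduced from the finiteness of the dissipation.

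\subsection{The Landau equation}\label{sec:introL}

Let $A$ be a Borel function with $c_B^{-1}\Phi\leq A\leq c_B\Phi$, where $\Phi$ is as in Assumption \ref{ass:B}. The Landau equation is
\[
\partial_tf=\nabla\cdot\int A(r)\,\big(r^2\mathrm{Id}-z\otimes z\big)(\nabla_v-\nabla_{v_*})F\dd v_*\;.
\]
The Coulomb case is $d=3$, $A=r^{-3}$. We write $(x\wedge y)_{ij}=x_iy_j-x_jy_i$ for $i<j$, and set
\[
L=z\wedge(\nabla_v-\nabla_{v_*})\;,\qquad\lgrad\phi=z\wedge\big(\nabla\phi(v)-\nabla\phi(v_*)\big)\;,\qquad D^L(f)=\frac12\int\frac{|LF|^2}{F}A\dd X\;.
\]
Here $D^L(f)=+\infty$ unless the distribution $LF$ is a locally integrable function on $\{z\neq0\}$. The rate equation is now
\begin{equation}\label{eq:gre}
\int\phi f_t-\int\phi f_s=\frac12\int_s^t\!\!\int\lgrad\phi\cdot U_\tau\dd X\dd\tau\;,\qquad\phi\in C_c^\infty(\R^d)\;,
\end{equation}
and $\cA^L_T(f)$ is the infimum of $\frac12\int_0^T\!\int|U|^2/(AF)$ over its solutions $U$. An H-solution is a curve of finite energy with $\int_0^TD^L(f_t)\dd t<\infty$ for which \eqref{eq:gre} holds with $U=-A\,LF$.

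\begin{theorem}\label{thm:landau}
Theorem \ref{thm:main} and Corollary \ref{cor:H} hold for the Landau equation, with $D^L$ and $\cA_T^L$ in place of $D$ and $\cA_T$, for all $d\geq2$, $\gamma_0\geq-4$ and $\gamma\in\R$.
\end{theorem}

\subsection{Connection to the literature}

The collision rate equation, the action and the functional $J_T$ are due to Erbar \cite{Erb}, whose generalized structures follow \cite{PRST}. Erbar and He \cite{EH} treated a fuzzy Boltzmann equation by the same method. For hard spheres, Basile, Benedetto and Orrieri \cite{BBO} gave a variational characterization of large deviation type among curves of bounded energy. For soft potentials without cutoff, Carrillo, Delgadino and Wu \cite{CDW} studied the grazing limit using a notion of gradient flow solution; they note that Erbar's characterization was not available for their kernels.

The identity \eqref{eq:H} is due to Lu \cite{Lu99} for hard potentials with cutoff. For soft potentials, the solutions of \cite{Vil98} and of \cite{CCL}, where $-4\leq\gamma<0$, come with the inequality only. We are not aware of an earlier proof of \eqref{eq:H} for general H-solutions with very soft or Coulomb potentials.

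For the Landau equation, Carrillo, Delgadino, Desvillettes and Wu \cite{CDDW} obtained the gradient flow characterization for $d=3$ and $A=r^\gamma$ with $-3<\gamma\leq0$. They assume $(1+|v|)^{2-\gamma}f\in L^\infty_t(L^1\cap L^p)$ for some $p>3/(3+\gamma)$. Recently Duong and He \cite{DH} removed the $L^p$ bound for the regularized kernels $A\asymp(1+r^2)^{\gamma/2}$, $\gamma\leq1$, with a moment of order $2+\max(\gamma,0)$. They point out that their method does not apply to $A=r^\gamma$.

We use several known ideas. The regularized entropy $\cH(P_\delta f)$ and its first variation are studied in \cite{CDDW}. The compatibility of Gaussian convolution with collisions goes back to \cite{Bob,TV}; Lemma \ref{lem:coupling} is a version of it at fixed deviation angle. The commutation of $L$ with this convolution is the key point of \cite{DH}, and the two-particle viewpoint is also central to \cite{GS}. The second order cancellation behind the exponent $-4$ is Villani's \cite{Vil98}, and Lemma \ref{lem:one} follows \cite{ADVW}.

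We prove nothing about uniqueness, which fails in our class for hard spheres \cite{LW}, or about the limit of Kac's walk. For $\gamma_0<-4$ we show that the dual form of Theorem \ref{thm:main} can fail when $d\geq5$, but we do not decide the primal form stated above.

\subsection{Organization}
Section \ref{sec:prelim} contains the coupling and the a priori estimates. Section \ref{sec:action} deals with collision rates and their action. The chain rule and the results on the Boltzmann equation are proved in Section \ref{sec:var}, and Theorem \ref{thm:landau} in Section \ref{sec:landau}. Appendix \ref{sec:app} discusses the exponent $-4$.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ depend only on $d$ and the data in Assumption \ref{ass:B}, unless indicated otherwise. We write $\gamma_+=\max(\gamma,0)$, $\mathsf B_\ell=\{|v|\le\ell\}$, and $f_*=f(v_*)$, $f'=f(v')$, $f'_*=f(v'_*)$.

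\subsection{Hellinger dissipation}

Put
\[
h(s,t)=(\sqrt s-\sqrt t)^2\;,\qquad\Up(x)=(e^{|x|}-1)^2\;.
\]
The function $h$ is convex and $1$-homogeneous, hence subadditive. The function $\sqrt\Up$ is convex and vanishes at $0$, so $\Up(\lambda x)\leq\lambda^2\Up(x)$ for $0\leq\lambda\leq1$. The two are related by
\begin{equation}\label{eq:hUp}
\Up\big(\tfrac12\log(s/t)\big)\min(s,t)=h(s,t)\;,\qquad s,t>0\;.
\end{equation}
We work with an angular kernel that is bounded from below, and set
\[
\bar b=\max(b,1)\;,\qquad\dd m=\bar b(\theta)\dd\xi\;,\qquad\cI(f)=\int\Phi\,h(F,F')\dd m\;.
\]

\begin{lemma}\label{lem:gap}
We have $\cI(f)\leq C\int B\,h(F,F')\dd\xi$.
\end{lemma}

\begin{proof}
Let $b_0=\min(b,1)\one_{\theta\le\pi/2}$. Expand $a\in L^2(S^{d-1})$ in spherical harmonics, $a=\sum a_l$. The Funk--Hecke formula gives
\[
\iint b_0(\theta)\big(a(k)-a(\sigma)\big)^2\dd k\dd\sigma=2\sum_{l\geq1}\lambda_l\|a_l\|_2^2\;,\qquad\lambda_l=\int b_0(\theta)\big(1-p_l(\cos\theta)\big)\dd\sigma\;,
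\]
where $p_l$ is the Gegenbauer polynomial with $p_l(1)=1$. For $l\geq1$ we have $p_l<1$ a.e.\ on $[-1,1]$, so $\lambda_l>0$. The operator with kernel $b_0$ is compact, so $\lambda_l\to\int b_0\dd\sigma>0$. Hence the left-hand side dominates $c\iint(a(k)-a(\sigma))^2$. Apply this to $a=\sqrt F$ on each sphere $\{w,r\text{ fixed}\}$ and integrate with the weight $\Phi$.
\end{proof}

\subsection{Gaussian regularization}

For $0<\delta\leq1$ let $M_\delta(v)=(\pi\delta^2)^{-d/2}e^{-|v|^2/\delta^2}$ and $M_\delta(X)=M_\delta(v)M_\delta(v_*)$. We denote convolution with $M_\delta$, on $\R^d$ or on $\R^{2d}$, by $P_\delta$. In the coordinates $(w,z)$,
\[
P_\delta F(w,z)=\E\,F(w+\delta N_1,z+\delta N_2)\;,
\]
where $N_1,N_2$ are independent standard Gaussian vectors in $\R^d$. Given a probability density $f$ of finite energy, we always write
\[
g=P_\delta f\;,\qquad G=gg_*=P_\delta F\;,\qquad G'=g'g'_*\;.
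\]
Since $c_{f,\delta}\,e^{-2|v|^2/\delta^2}\leq g\leq M_\delta(0)$, the function $\log g$ grows at most quadratically and $\cH(g)$ is finite. Moreover,
\begin{equation}\label{eq:Hconv}
\lim_{\delta\to0}\cH(P_\delta f)=\cH(f)\in(-\infty,+\infty]\;.
\end{equation}
Indeed, $\cH(P_\delta f)\leq\cH(f)$ by Jensen's inequality. The opposite bound in the limit follows from the convergence of the energy and the lower semicontinuity of the entropy relative to a Gaussian.

Set $\Phi_\delta(r)=\Phi(\max(r,\delta))$ and $n=\max(|\gamma_0|,|\gamma|)$. As $\log\Phi$ is an $n$-Lipschitz function of $\log r$,
\begin{equation}\label{eq:temp}
\Phi_\delta(r)\leq\big(1+|r-\tilde r|/\delta\big)^n\,\Phi_\delta(\tilde r)\;,\qquad\text{and hence}\qquad P_\delta(\Phi_\delta^{\pm1})\leq C\,\Phi_\delta^{\pm1}\;.
\end{equation}

\begin{lemma}[Coupling at fixed angle]\label{lem:coupling}
There is a Markov kernel $K_\delta$ on $\Omega$, symmetric with respect to $m$, with the following property. If $\tilde\xi$ has law $K_\delta(\xi,\cdot)$, then its incoming pair $\tilde X$ has density $M_\delta(\cdot-X)$ and its outgoing pair $\tilde X'$ has density $M_\delta(\cdot-X')$.
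\end{lemma}

\begin{proof}
We use the skew product representation \cite[\S7.15]{IM}. Let $\rho$ be a $d$-dimensional Bessel process started at $r>0$, let $\tau_t=\int_0^t\rho_s^{-2}\dd s$, and let $Z$ be an independent Brownian motion on $S^{d-1}$ started at $k$. Then $\rho_tZ_{\tau_t}$ is a Brownian motion in $\R^d$ started at $rk$.

Let $(R_s)$ be Brownian motion on $SO(d)$ started at the identity. Its generator is half the sum of the squares of the infinitesimal rotations in the coordinate planes. On the sphere this sum is the Laplace--Beltrami operator, so $R_se$ has the law of spherical Brownian motion at time $s$ started at $e$, for \emph{every} unit vector $e$. Also, $R_s^{-1}$ has the same law as $R_s$. Take $N_1,\rho,R$ independent, put $\tau=\tau_{\delta^2}$, and let $K_\delta(\xi,\cdot)$ be the law of
\[
\tilde\xi=(w+\delta N_1,\ \rho_{\delta^2},\ R_\tau k,\ R_\tau\sigma)\;,\qquad\text{where }\xi=(w,r,k,\sigma)\;.
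\]
The angle $\theta$ is preserved. The skew product, applied once with $k$ and once with $\sigma$, gives the two marginals.

Up to a constant, $\dd m=\dd w\;r^{d-1}\dd r\;\bar b(\theta)\dd k\dd\sigma$. The Bessel process is reversible with respect to $r^{d-1}\dd r$, and $\tau$ is unchanged by time reversal on $[0,\delta^2]$. Hence the joint measure of $(r,\rho_{\delta^2},\tau)$ is symmetric in its first two entries. Given $\tau$, the map $(k,\sigma)\mapsto(R_\tau k,R_\tau\sigma)$ preserves $\bar b\dd k\dd\sigma$ and has the same law as its inverse. The step in $w$ is symmetric as well. So $K_\delta$ is symmetric.
\end{proof}

Viewing all quantities as functions on $\Omega$, we obtain, for $\psi$ of at most quadratic growth,
\begin{equation}\label{eq:K}
K_\delta F=G\;,\qquad K_\delta F'=G'\;,\qquad K_\delta\dgrad\psi=\dgrad P_\delta\psi\;,\qquad K_\delta(\Phi_\delta^{\pm1})\leq C\Phi_\delta^{\pm1}\;.
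\end{equation}

\begin{lemma}\label{lem:diss}
For all $0<\delta\le1$ we have $\int\Phi_\delta\,h(G,G')\dd m\leq C(1+\cI(f))$.
\end{lemma}

\begin{proof}
For any $F_1\geq0$ on $\R^{2d}$, Jensen's inequality and Lemma \ref{lem:coupling} give
\[
\int\Phi_\delta\,h\big(P_\delta F_1,(P_\delta F_1)'\big)\dd m\leq\int(K_\delta\Phi_\delta)\,h(F_1,F_1')\dd m\leq C\int\Phi_\delta\,h(F_1,F_1')\dd m\;.
\]
If $\gamma_0\leq0$, then $\Phi_\delta\leq\Phi$ and we take $F_1=F$. If $\gamma_0>0$, we take $F_1=F\one_{r\geq\delta}$, and by subadditivity it remains to treat $F\one_{r<\delta}$. This function has mass at most one. By convexity and homogeneity it is therefore enough to bound
\[
\int\Phi_\delta\,h\big(M_\delta(X-Y),M_\delta(X'-Y)\big)\dd m
\]
uniformly over points $Y$ with $|z_Y|<\delta$. The ratio of the two Gaussians is $\exp((z'-z)\cdot z_Y/\delta^2)$, and $|z'-z|\leq\theta r$. Hence
\[
h\big(M_\delta(X-Y),M_\delta(X'-Y)\big)\leq M_\delta(X-Y)\,\Up\big(\theta r/(2\delta)\big)\leq M_\delta(X-Y)\,\theta^2e^{2r/\delta}\;.
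\]
By \eqref{eq:temp} the integral is at most $C\Phi(\delta)\leq C$.
\end{proof}

\subsection{Estimates from the dissipation}

We first separate the displacements of the two particles. Put
\[
\cS_\delta(f)=\int\Phi_\delta\,g_*\,h(g,g')\dd m\;.
\]

\begin{lemma}\label{lem:one}
We have $\cS_\delta(f)\leq C_\delta\big(1+\cI(f)+\cE_{\gamma_+}(f)\big)$.
\end{lemma}

\begin{proof}
By \eqref{eq:temp} we have $\int\Phi_\delta G\dd X\leq C_\delta(1+\cE_{\gamma_+}(f))$, and we may assume that this is finite. With $a=\sqrt g$,
\[
2(a'a'_*-aa_*)=(a'-a)(a'_*+a_*)+(a'+a)(a'_*-a_*)\;.
\]
Squaring and dropping non-negative terms gives
\[
g_*h(g,g')\leq4h(G,G')+2(g'g_*+gg'_*-G-G')\;.
\]
We integrate against $\Phi_\delta b_j\dd\xi$, where $b_j=\bar b\,\one_{\theta\geq1/j}$ is integrable. By \eqref{eq:sym}, the last term contributes $4\int\Phi_\delta b_j\,g_*(g'-g)\dd\xi$. The change of variables $v\mapsto v'$ in the cancellation lemma \cite[Lem.~1]{ADVW} states that, for fixed $v_*$,
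\[
\iint\Phi_\delta(r)b_j(\theta)g(v')\dd v\dd\sigma=\iint\Phi_\delta\Big(\frac r{\cos(\theta/2)}\Big)\frac{b_j(\theta)}{\cos^d(\theta/2)}\,g(v)\dd v\dd\sigma\;.
\]
Thus that contribution is at most
\[
4\int\big(\cos^{-d-n}(\theta/2)-1\big)\Phi_\delta G\dd m\leq C\int\Phi_\delta G\dd X\;.
\]
Let $j\to\infty$ and use Lemma \ref{lem:diss}.
\end{proof}

Let $\varrho=\min(1,\theta r,\theta r^2)$. The $z$-gradient of $\phi(v)+\phi(v_*)$ is $\frac12(\nabla\phi(v)-\nabla\phi(v_*))$, and $z$ is joined to $z'$ by an arc of radius $r$ and length $\theta r$. Therefore
\begin{equation}\label{eq:rho}
|\dgrad\phi|\leq C\|\phi\|_{C^2_b}\,\varrho\;.
\end{equation}

\begin{lemma}[Moments]\label{lem:mom}
For every tight family $\mathcal K$ of probability densities there is $C_{\mathcal K}$ such that
\[
\cE_{\gamma_+}(f)+\int\varrho^2\,\Phi F\dd m\leq C_{\mathcal K}\big(1+\cE_2(f)+\cI(f)\big)\qquad\text{for all }f\in\mathcal K\;.
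\]
\end{lemma}

\begin{proof}
For $r\leq1$ we have $\varrho^2\Phi\leq\theta^2$, because $\gamma_0\geq-4$. If $\gamma\leq0$, then $\varrho^2\Phi\leq\theta^2(1+r^2)$ everywhere and the claim follows. So let $\gamma>0$. In this proof constants may depend on $\mathcal K$.

\emph{Step 1: The moment of order $\gamma$.} Let $\chi(r)=\min(r,R)^\gamma$, $\ell\geq1$ and $\eta=\int_{|v|>\ell}f$. On the set
\[
\Omega_0=\{|v|\leq\ell,\ |v_*|>5\ell,\ \theta\geq\pi/3\}
\]
we have $r>4\ell$ and $r\geq|v_*|/2$. Also $|v'-v|$ and $|v'_*-v|$ are at least $r/2$ there, so $|v'|,|v'_*|>\ell$. Using $F\leq2F'+2h(F,F')$, the symmetry \eqref{eq:sym} and $\chi(r)\leq2^\gamma(\chi(|v|)+\chi(|v_*|))$, we get
\[
c(1-\eta)\Big(\int\chi(|v|)f-(5\ell)^\gamma\Big)\leq\int_{\Omega_0}\chi(r)F\dd\xi\leq2\cI(f)+2^{\gamma+2}\eta\int\chi(|v|)f\;,
\]
where $c$ depends only on $d$ and $\gamma$. Choose $\ell$ so large that the last term can be absorbed for all $f\in\mathcal K$, and let $R\to\infty$. This gives $\cE_\gamma(f)\leq C(1+\cI(f))$.

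\emph{Step 2: Grazing collisions.} Let $g=P_1f$ and $\hat g=P_{1/2}f$. Choose $\ell$ such that $\int_{\mathsf B_\ell}g\geq3/4$ for all $f\in\mathcal K$. Given $y\neq0$, let $j$ be the least integer with $j|y|>2\ell$. Then $\int_{\mathsf B_\ell}(g(v)-g(v+jy))\dd v\geq1/2$, and telescoping yields
\begin{equation}\label{eq:shift}
\int_{\mathsf B_{3\ell}}|g(v+y)-g(v)|\dd v\geq\frac1{2j}\geq c\min(1,|y|)\;.
\end{equation}
By Cauchy--Schwarz, $\int_{\mathsf B_{3\ell}}h(g(v),g(v+y))\dd v\geq c\min(1,|y|)^2$. For $v\in\mathsf B_{3\ell}$ and all $x$ we have $M_1(v+x)\geq cM_{1/2}(x)$, so
\begin{equation}\label{eq:harnack}
g(v-z)\geq c\,\hat g(-z)\;,\qquad v\in\mathsf B_{3\ell}\;,\ z\in\R^d\;.
\end{equation}
Write $\cS_1(f)$ in the variables $(v,z,\sigma)$. The vector $y=v'-v$ does not depend on $v$, and $|y|\geq\theta r/4$. Hence
\[
\cS_1(f)\geq c\int\omega(|z|)\hat g(-z)\dd z\;,\qquad\omega(r):=\max(r,1)^\gamma\int\min(1,\theta r)^2\,\bar b\dd\sigma\;.
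\]
The function $\omega$ is non-decreasing, and centered Gaussian noise increases the norm of a given vector with probability at least $1/2$. So $\int\omega(|v|)f\leq2\int\omega(|v|)\hat g$, which is at most $C(1+\cI(f))$ by Lemma \ref{lem:one} and Step 1. Finally, since $\omega(2r)\leq2^{\gamma+2}\omega(r)$,
\[
\int\varrho^2\Phi\,\bar b\dd\sigma\leq C+\omega(r)\leq C\big(1+\omega(|v|)+\omega(|v_*|)\big)\;.
\]
Integrating against $F$ concludes the proof.
\end{proof}

The values of a weakly continuous curve on $[0,T]$ form a tight family, so Lemma \ref{lem:mom} applies along the curve with a single constant.

\section{Collision rates and their action}\label{sec:action}

\subsection{The collision rate equation}

\begin{definition}
We write $(f,U)\in\CE_T$ if $(f_t)$ is a curve of finite energy, $U$ is a Borel function on $[0,T]\times\Omega$, and for each $\phi\in C_c^\infty(\R^d)$ the function $\dgrad\phi\,U$ is integrable and \eqref{eq:cre} holds.
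\end{definition}

The same integrability is understood in \eqref{eq:gre}. In \cite{Erb} the rates are measures, but they have densities as soon as the dissipation and the action are finite. In all action integrals below, the integrand is $0$ where $U=0$, and it is $+\infty$ where $U\neq0$ and the denominator vanishes.

We will control $U$ in $L\log L$, using the following duality.

\begin{lemma}\label{lem:young}
For $u,x\geq0$ and $0<\eps\leq1$,
\begin{equation}\label{eq:young}
ux\leq\eps^{-1}u\log(1+u)+\eps\Up(x)\;.
\end{equation}
Moreover, let $\nu$ be a measure and $u$ a function with $\int|u|\log(1+|u|)\dd\nu<\infty$. If $x_j\to x$ $\nu$-a.e.\ and $\sup_j\int\Up(cx_j)\dd\nu<\infty$ for some $c>0$, then $ux\in L^1(\nu)$ and $ux_j\to ux$ in $L^1(\nu)$.
\end{lemma}

\begin{proof}
If $x\leq\log(1+u/\eps)$, then $x\leq\eps^{-1}\log(1+u)$. Otherwise $u\leq\eps(e^x-1)$, and $x\leq e^x-1$. This proves \eqref{eq:young}.

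Fatou's lemma gives $\int\Up(cx)\dd\nu<\infty$, so $ux\in L^1(\nu)$. By convexity, $y_j=c|x_j-x|/2$ satisfies $\sup_j\int\Up(y_j)\dd\nu<\infty$. By \eqref{eq:young},
\[
|u|y_j\leq\min\big(|u|y_j,\ \eps^{-1}|u|\log(1+|u|)\big)+\eps\Up(y_j)\;.
\]
The integral of the first term tends to zero by dominated convergence, and $\eps$ is arbitrary.
\end{proof}

\subsection{Dissipation potentials}

We allow the following structures, which include those of \cite[Section 4]{Erb}.

\begin{assumption}\label{ass:gen}
The function $\Psi^*:\R\to[0,\infty)$ is convex, even, superlinear and differentiable, with $\Psi^*(0)=0$. The function $\Theta:[0,\infty)^2\to[0,\infty)$ is concave, symmetric and $1$-homogeneous, with $\Theta(s,0)=0$. They are linked by
\[
(\Psi^*)'(\log s-\log t)\,\Theta(s,t)=s-t\;,\qquad s,t>0\;.
\]
\end{assumption}

Let $\Psi$ be the Legendre transform of $\Psi^*$. For $s,t>0$ put
\[
\alpha(s,t,u)=\Theta(s,t)\,\Psi\big(u/\Theta(s,t)\big)\;,\qquad\Gamma(s,t)=\Theta(s,t)\,\Psi^*(\log s-\log t)\;.
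\]
For $st=0$ we set $\alpha=0$ if $u=0$ and $\alpha=+\infty$ otherwise, and we extend $\Gamma$ by its lower limit. The quadratic structure is given by $\Psi^*(x)=x^2/2$ and $\Theta=\Lambda$. The $\cosh$ structure is given by $\Psi^*(x)=4(\cosh(x/2)-1)$ and $\Theta=\sqrt{st}$. The next lemma allows us to treat all structures with one chain rule.

\begin{lemma}\label{lem:struct}
For all $s,t\geq0$ and $u\in\R$,
\[
\Gamma(s,t)\geq h(s,t)\;,\qquad\alpha(s,t,u)+\Gamma(s,t)\geq\frac{|u|}2\log\Big(1+\frac{|u|}{\min(s,t)}\Big)\;.
\]
\end{lemma}

\begin{proof}
The case $st=0$ follows from the case $st>0$ and our conventions. By symmetry and homogeneity we may take $t=1$ and $s=e^\eta$ with $\eta\geq0$. Put $\Theta_0=\Theta(e^\eta,1)$. Being concave and non-negative, $\Theta(\cdot,1)$ is non-decreasing. Hence $\Theta_0\,(\Psi^*)'(x)\geq e^x-1$ for $0\leq x\leq\eta$, and the reverse inequality holds for $x\geq\eta$.

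The first fact gives $\Gamma\geq e^\eta-1-\eta\geq(e^{\eta/2}-1)^2$. The second gives $\Theta_0\Psi^*(x)\leq\Gamma+e^x-1-x$ for all $x\geq0$. Therefore
\[
\alpha+\Gamma\geq\sup_{x\geq0}\big(|u|x-e^x+1+x\big)=(1+|u|)\log(1+|u|)-|u|\geq\tfrac12|u|\log(1+|u|)\;.\qedhere
\]
\end{proof}

\section{Variational characterization for the Boltzmann equation}\label{sec:var}

The main step is the following proposition.

\begin{proposition}[Chain rule]\label{prop:chain}
Let $B$ satisfy Assumption \ref{ass:B}. Let $(f,U)\in\CE_T$ be such that $\cH(f_t)<\infty$ for some $t$ and
\begin{equation}\label{eq:hyp}
\int_0^T\!\!\int_\Omega\Big[B\,h(F,F')+|U|\log\Big(1+\frac{|U|}{B\min(F,F')}\Big)\Big]\dd\xi\dd t<\infty\;.
\end{equation}
Then $\cH(f_t)<\infty$ for all $t$, the function $U\dgrad\log f$ is integrable, and
\begin{equation}\label{eq:chain}
\cH(f_t)-\cH(f_s)=\frac14\int_s^t\!\!\int_\Omega U_\tau\,\dgrad\log f_\tau\dd\xi\dd\tau\;,\qquad0\leq s\leq t\leq T\;.
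\end{equation}
\end{proposition}

By \eqref{eq:hyp}, $U$ vanishes a.e.\ outside $\{FF'>0\}$, and the integrand in \eqref{eq:chain} is taken to be zero there. We prepare the proof with an estimate in which the singular weight $\Phi$ appears on the left and only the regular weight $\Phi_\delta$ appears on the right.

\begin{lemma}[Main estimate]\label{lem:key}
There is $C_0=C_0(d)\geq1$ such that, for all $0<\delta\le1$, all $f$ and all Borel functions $\psi$ of at most quadratic growth,
\begin{equation}\label{eq:key}
\int\Up\Big(\frac{\dgrad P_\delta\psi}{C_0}\Big)\,\Phi\min(F,F')\dd m\leq C\int\Up(\dgrad\psi)\,\Phi_\delta\min(G,G')\dd m\;.
\end{equation}
\end{lemma}

\begin{proof}
Put $C_0=2\,\E[|N_2|\sinh|N_2|]\geq1$ and $Q=\Phi_\delta\Up(\dgrad\psi)$.

\emph{The region $r\geq\delta$.} By \eqref{eq:K}, Jensen's inequality for $\sqrt\Up$ and Cauchy--Schwarz,
\[
\Phi\,\Up(\dgrad P_\delta\psi)\leq\Phi_\delta\Big(K_\delta\sqrt{\Up(\dgrad\psi)}\Big)^2\leq\Phi_\delta\,K_\delta(\Phi_\delta^{-1})\,K_\delta Q\leq C\,K_\delta Q\;.
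\]
Integrate against $\min(F,F')\dd m$. The symmetry of $K_\delta$ and the inequality $K_\delta\min(F,F')\leq\min(G,G')$ give the required bound.

\emph{The region $r<\delta$.} The function $\psi^\oplus(w,z)=\psi(v)+\psi(v_*)$ is even in $z$. Moving the shift by $z$ onto the Gaussian density, we find
\begin{equation}\label{eq:cosh}
P_\delta\psi^\oplus(w,z)=e^{-r^2/(2\delta^2)}\,\E\big[\cosh(z\cdot N_2/\delta)\,\psi^\oplus(\hat X)\big]\;,
\end{equation}
where $\hat X$ has coordinates $(w+\delta N_1,\delta N_2)$. Thus $\dgrad P_\delta\psi(\xi)=\E[q(N_2)\psi^\oplus(\hat X)]$ with
\[
q(y)=e^{-r^2/(2\delta^2)}\big(\cosh(z'\cdot y/\delta)-\cosh(z\cdot y/\delta)\big)\;.
\]
Since $|z'-z|\leq\theta r$ and $\sinh(r|y|/\delta)\leq(r/\delta)\sinh|y|$, we have
\[
|q(y)|\leq\theta\,(r/\delta)^2\,|y|\sinh|y|\;.
\]
Since $|z'|=|z|$, the function $q$ has mean zero on every sphere centered at the origin. We may therefore subtract from $\psi^\oplus(\hat X)$ its average over the direction of $N_2$. By evenness, this is also its average over any hemisphere. Let $\hat\sigma$ be uniformly distributed on the hemisphere centered at $N_2/|N_2|$, and put $\hat\xi=(\hat X,\hat\sigma)\in\Omega$. We obtain
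\[
\frac{|\dgrad P_\delta\psi(\xi)|}{C_0}\leq\lambda\,\E\big[p\,|\dgrad\psi(\hat\xi)|\big]\;,\qquad\lambda=\frac\theta2\Big(\frac r\delta\Big)^2\leq1\;,\quad p=\frac{2|N_2|\sinh|N_2|}{C_0}\;.
\]
Here $\E p=1$. Let $W=e^{|N_2|}\Phi(\delta)/\Phi_\delta(\delta|N_2|)$. By \eqref{eq:temp} we have $\E[p^2W]\leq C$, so Jensen and Cauchy--Schwarz give
\[
\Up\Big(\frac{\dgrad P_\delta\psi(\xi)}{C_0}\Big)\leq\lambda^2\Big(\E\Big[p\sqrt{\Up(\dgrad\psi(\hat\xi))}\Big]\Big)^2\leq\frac{C\lambda^2}{\Phi(\delta)}\,\E\big[e^{-|N_2|}Q(\hat\xi)\big]\;.
\]
As $\gamma_0\geq-4$, we have $\Phi(r)\lambda^2\leq\theta^2(r/\delta)^{4+\gamma_0}\Phi(\delta)\leq\theta^2\Phi(\delta)$.

The law of $\hat\xi$ has density $2M_\delta(\hat X-X_0)$ with respect to the measure $\dd\hat\xi$ on $\Omega$, where $X_0$ has coordinates $(w,0)$. For $r<\delta$ we have $|\hat z-z|^2\leq|\hat z|^2+2\delta|\hat z|+\delta^2$, and the same bound holds for $|\hat z'-z|^2$. Consequently
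\begin{equation}\label{eq:gauss}
e^{-|\hat z|/\delta}M_\delta(\hat X-X_0)\leq e^{1/2}\min\big(M_\delta(\hat X-X),M_\delta(\hat X'-X)\big)\;.
\end{equation}
Altogether, for $r<\delta$,
\[
\Phi(r)\,\Up\Big(\frac{\dgrad P_\delta\psi(\xi)}{C_0}\Big)\leq C\theta^2\int_\Omega Q(\hat\xi)\min\big(M_\delta(\hat X-X),M_\delta(\hat X'-X)\big)\dd\hat\xi\;.
\]
Integrate against $F\dd m$ and use $\int\theta^2\bar b\dd\sigma<\infty$. The result is at most $C\int Q\min(G,G')\dd\xi$, and $\dd\xi\leq\dd m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
On $[0,T]\times\Omega$ put $\dd\nu=\Phi\min(F_t,F_t')\dd m\dd t$. By \eqref{eq:hyp} and $B\leq c_B\Phi\bar b$, we can write $U\dd\xi\dd t=u\dd\nu$ with $\int|u|\log(1+|u|)\dd\nu<\infty$. By Lemmas \ref{lem:gap} and \ref{lem:mom}, both $\cI(f_t)$ and $\cE_{\gamma_+}(f_t)$ are integrable in time, and $\int\varrho^2\dd\nu<\infty$.

\emph{Step 1: Test functions.} Since $\Up(\varrho)\leq3\varrho^2$, inequality \eqref{eq:young} gives $\int_0^T\!\int\varrho|U|<\infty$. By \eqref{eq:rho}, a cutoff and dominated convergence, \eqref{eq:cre} extends to all smooth $\phi\in C_b^2(\R^d)$.

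\emph{Step 2: The regularized entropy.} Fix $\delta$ and $\eps>0$, and let $g_t=P_\delta f_t$. By Step 1, for every $x$ the map $t\mapsto g_t(x)$ is absolutely continuous, with derivative
\[
\dot g_t(x)=\frac14\int\dgrad[M_\delta(x-\cdot)]\,U_t\dd\xi\;.
\]
By \eqref{eq:rho},
\[
\int\big|\dgrad[M_\delta(x-\cdot)](\xi)\big|\dd x=\sup_{\|\psi\|_\infty\leq1}\dgrad P_\delta\psi(\xi)\leq C_\delta\,\varrho(\xi)\;.
\]
Let $\beta_\eps(a)=\int_0^a(1+\log(y+\eps))\dd y$ and $\psi_{\eps,t}=\log(g_t+\eps)$. The function $\psi_{\eps}$ is bounded. We apply the ordinary chain rule for each $x$, then Fubini's theorem, and obtain
\begin{equation}\label{eq:reg}
\int\beta_\eps(g_t)-\int\beta_\eps(g_s)=\frac14\int_{[s,t]\times\Omega}u\;\dgrad P_\delta\psi_{\eps}\dd\nu\;.
\end{equation}

\emph{Step 3: The limit $\eps\to0$.} By monotone convergence, the left-hand side of \eqref{eq:reg} tends to $\cH(g_t)-\cH(g_s)$, and $P_\delta\psi_\eps\to P_\delta\log g$ pointwise. We have
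\[
|\dgrad\psi_\eps|\leq|\log(g'/g)|+|\log(g'_*/g_*)|\;,\qquad\min(G,G')\leq(g_*+g'_*)\min(g,g')\;,
\]
and the second bound also holds with the particles exchanged. Hence, by \eqref{eq:hUp},
\[
\Up\big(\tfrac14\dgrad\psi_\eps\big)\min(G,G')\leq(g_*+g'_*)\,h(g,g')+(g+g')\,h(g_*,g'_*)\;.
\]
Lemma \ref{lem:key}, the symmetries \eqref{eq:sym} and Lemma \ref{lem:one} now give
\[
\sup_\eps\int\Up\Big(\frac{\dgrad P_\delta\psi_\eps}{4C_0}\Big)\dd\nu\leq C\int_0^T\cS_\delta(f_t)\dd t<\infty\;.
\]
By Lemma \ref{lem:young} we can pass to the limit in \eqref{eq:reg}:
\begin{equation}\label{eq:reg2}
\cH(P_\delta f_t)-\cH(P_\delta f_s)=\frac14\int_{[s,t]\times\Omega}u\;\dgrad P_\delta\log P_\delta f\dd\nu\;.
\end{equation}

\emph{Step 4: The limit $\delta\to0$.} Apply Lemma \ref{lem:key} with $\psi=\frac12\log g$. By \eqref{eq:hUp} and Lemma \ref{lem:diss},
\begin{equation}\label{eq:unif}
\sup_\delta\int\Up\Big(\frac{\dgrad P_\delta\log P_\delta f}{2C_0}\Big)\dd\nu\leq C\int_0^T\big(1+\cI(f_t)\big)\dd t<\infty\;.
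\end{equation}
Fix a time, and let $v$ be a Lebesgue point of $f$ with $f(v)>0$. We claim that
\[
P_\delta\log P_\delta f(v)=\int M_1(y)\log(P_\delta f)(v+\delta y)\dd y\longrightarrow\log f(v)\;.
\]
By Jensen's inequality the left-hand side is at most $\log P_\delta P_\delta f(v)$, which tends to $\log f(v)$. Conversely, $P_\delta f(v+\delta y)\to f(v)$ for each $y$, since $v$ is a Lebesgue point. For small $\delta$ we also have
\[
P_\delta f(v+\delta y)\geq c\,e^{-(|y|+1)^2}\delta^{-d}\int_{v+\mathsf B_\delta}f\geq c\,e^{-(|y|+1)^2}f(v)\;.
\]
Fatou's lemma gives the lower bound, and the claim follows.

By \eqref{eq:sym}, for $\nu$-a.e.\ $(t,\xi)$ all four velocities are such points. So $\dgrad P_\delta\log P_\delta f\to\dgrad\log f$ $\nu$-a.e. By \eqref{eq:unif} and Lemma \ref{lem:young}, $U\dgrad\log f$ is integrable and the right-hand side of \eqref{eq:reg2} converges to that of \eqref{eq:chain}. By \eqref{eq:Hconv}, finiteness of the entropy at one time implies finiteness at all times, and \eqref{eq:chain} holds.
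\end{proof}

We now turn to the variational statements. For $(f,U)\in\CE_T$ and a structure as in Assumption \ref{ass:gen}, put
\[
\cL_T(f,U)=\cH(f_T)-\cH(f_0)+\frac14\int_0^T\!\!\int_\Omega\big[\alpha(F,F',U/B)+\Gamma(F,F')\big]B\dd\xi\dd t\;.
\]
On $\{B=0\}$ the integrand is $0$ if $U=0$ and $+\infty$ otherwise.

\begin{theorem}\label{thm:gen}
Let Assumptions \ref{ass:B} and \ref{ass:gen} hold, and let $(f,U)\in\CE_T$ with $\cH(f_0)<\infty$. Then $\cL_T(f,U)\geq0$. Equality holds exactly when $(f_t)$ is an H-solution and $U=B(F-F')$ a.e.
\end{theorem}

\begin{proof}
For $s,t>0$, the Fenchel--Young inequality gives
\begin{equation}\label{eq:FY}
\alpha(s,t,u)+\Gamma(s,t)-u\log(s/t)\geq0\;,
\end{equation}
with equality exactly when $u=\Theta(s,t)(\Psi^*)'(\log(s/t))=s-t$.

If the integral in $\cL_T$ is infinite, then $\cL_T=+\infty$. Otherwise Lemma \ref{lem:struct} yields \eqref{eq:hyp}, and the chain rule gives
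\begin{equation}\label{eq:gapL}
\cL_T(f,U)=\frac14\int_0^T\!\!\int_\Omega\Big[\alpha(F,F',U/B)+\Gamma(F,F')-\frac UB\log\frac F{F'}\Big]B\dd\xi\dd t\;.
\end{equation}
On $\{FF'>0\}$ the integrand is non-negative by \eqref{eq:FY}. On $\{FF'=0\}$ we have $U=0$, and the integrand is $B\,\Gamma(F,F')\geq B\,h(F,F')$. So $\cL_T\geq0$, and $\cL_T=0$ forces $U=B(F-F')$ a.e.\ on both sets. In that case $\int_0^TD(f_t)\dd t=-\frac14\int_0^T\!\int U\dgrad\log f$ is finite, so $(f_t)$ is an H-solution.

Conversely, let $(f_t)$ be an H-solution and $U=B(F-F')$. Finiteness of the dissipation shows that $F$ and $F'$ vanish simultaneously a.e.\ on $\{B>0\}$. By the equality case of \eqref{eq:FY}, the integral term of $\cL_T$ equals $\int_0^TD(f_t)\dd t<\infty$. Then \eqref{eq:gapL} applies and gives $\cL_T=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:H}]
For the quadratic structure we have $J_T(f)=\inf_U\cL_T(f,U)$. Thus $J_T\geq0$, with equality for H-solutions.

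Suppose that $J_T(f)=0$. Then $\int_0^TD(f_t)\dd t<\infty$, and there are rates $U_j$ with $(f,U_j)\in\CE_T$ and $\cL_T(f,U_j)\to0$. In the quadratic case \eqref{eq:gapL} reads
\[
\cL_T(f,U_j)=\frac18\int_0^T\!\!\int_\Omega\frac{|U_j-B(F-F')|^2}{\Lambda(F,F')B}\dd\xi\dd t\;.
\]
Since $\Lambda(F,F')\leq(F+F')/2$, Lemma \ref{lem:mom} and \eqref{eq:rho} show that $\int_0^T\!\int|\dgrad\phi|^2\Lambda(F,F')B<\infty$ for every test function $\phi$. By Cauchy--Schwarz we can pass to the limit in \eqref{eq:cre}, so $(f_t)$ is an H-solution.

The corollary is \eqref{eq:chain} with $U=B(F-F')$.
\end{proof}

\section{Variational characterization for the Landau equation}\label{sec:landau}

In this section we prove Theorem \ref{thm:landau}. We have $L=2\,z\wedge\nabla_z$, so the components of $L$ generate rotations of $z$. They are therefore antisymmetric, annihilate functions of $r$ and commute with $P_\delta$. In particular $\lgrad P_\delta\psi=P_\delta\lgrad\psi$, and no coupling is needed. Put
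\[
\cI^L(f)=\int\Phi\frac{|LF|^2}F\dd X\;,\qquad\cS^L_\delta(f)=\int\Phi_\delta\,G\,|z\wedge\nabla\log g(v)|^2\dd X\;,\qquad\varrho_L=\min(r,r^2)\;.
\]
Note that $|\lgrad\phi|\leq C\|\phi\|_{C_b^2}\varrho_L$. Jensen's inequality for the probability measure $M_\delta(v-y)f(y)\dd y/g(v)$ gives $|\nabla\log g|^2\leq4\delta^{-2}\log(M_\delta(0)/g)$. So $\nabla\log g$ grows at most linearly, and $\int|\nabla g|^2/g<\infty$.

\begin{lemma}\label{lem:L}
Let $f$ be a probability density of finite energy and $0<\delta\leq1$. Then:
\begin{itemize}
\item[(i)] $\int\Phi_\delta|LG|^2/G\dd X\leq C(1+\cI^L(f))$;
\item[(ii)] $\cS^L_\delta(f)\leq C_\delta(1+\cI^L(f)+\cE_{\gamma_+}(f))$;
\item[(iii)] $\cE_{\gamma_+}(f)+\int\varrho_L^2\Phi F\dd X\leq C_{\mathcal K}(1+\cE_2(f)+\cI^L(f))$ for $f$ in a tight family $\mathcal K$;
\item[(iv)] $\int|\lgrad P_\delta\psi|^2\,\Phi F\dd X\leq C\int|\lgrad\psi|^2\,\Phi_\delta G\dd X$ for $\psi\in C^1$ with gradient of at most linear growth.
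\end{itemize}
\end{lemma}

\begin{proof}
In (i)--(iii) we may assume $\cI^L(f)<\infty$.

(i) Since $L$ commutes with cutoffs in $r$, we have $L(F\one_{r\geq\delta})=\one_{r\geq\delta}LF$ in the sense of distributions on $\R^{2d}$. If $\gamma_0\leq0$, then $LF$ is integrable on $\{r\leq1\}$. Removing the cutoff, we see that it is then the distributional derivative on all of $\R^{2d}$.

We now follow the proof of Lemma \ref{lem:diss}, with the convex $1$-homogeneous function $(s,y)\mapsto|y|^2/s$ in place of $h$. Jensen's inequality and \eqref{eq:temp} take care of $F$ if $\gamma_0\leq0$, and of $F\one_{r\geq\delta}$ if $\gamma_0>0$. For the remaining part, note that when $|z_Y|<\delta$,
\[
|L_XM_\delta(X-Y)|=2\delta^{-2}|z\wedge z_Y|\,M_\delta(X-Y)\leq2(r/\delta)M_\delta(X-Y)\;.
\]
So this part contributes at most $C\Phi(\delta)\leq C$.

(ii) Let $\chi(r)=\Phi_\delta(r)\min(1,(2-r/R)_+)$ and $a(z)=\chi(r)(r^2\mathrm{Id}-z\otimes z)$. Then $\nabla\cdot a=-(d-1)\chi z$. Expanding the square and integrating by parts in $v$ and in $v_*$ gives
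\begin{align*}
\int\chi\,G|z\wedge\nabla\log g(v)|^2-\frac12\int\chi\frac{|LG|^2}G&=\int\nabla g(v)\cdot a(z)\nabla g(v_*)\\
&=(d-1)\int\Big(d\,\chi+r\frac{\partial\chi}{\partial r}\Big)G\leq C\int\Phi_\delta G\;.
\end{align*}
Let $R\to\infty$ and use (i).

(iii) We have $\varrho_L^2\Phi\leq1+r^{2+\gamma_+}$, so only the case $\gamma>0$ needs an argument. Take $\delta=1$ and let $y\to0$ in \eqref{eq:shift}. By Cauchy--Schwarz we get $\int_{\mathsf B_{3\ell}}|e\cdot\nabla g|^2/g\geq c$ for every unit vector $e$. If $e\perp z$, then $|z\wedge\nabla g|\geq r|e\cdot\nabla g|$. Together with \eqref{eq:harnack} this gives
\[
\cS_1^L(f)\geq c\,\cE_{\gamma+2}(\hat g)\geq c\,\cE_{\gamma+2}(f)\;.
\]
By (ii), $\cE_{\gamma+2}(f)\leq C_{\mathcal K}(1+\cI^L(f)+\cE_\gamma(f))$. Lowering $\gamma$ lowers $\cI^L$, so this inequality also holds with $\gamma$ replaced by any $\gamma'\in(0,\gamma]$. Starting from $\gamma'=\min(\gamma,2)$, we reach $\cE_{\gamma+2}$ in finitely many steps.

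(iv) Put $Q=\Phi_\delta|\lgrad\psi|^2$. It suffices to show that $\Phi|\lgrad P_\delta\psi|^2\leq CP_\delta Q$ pointwise. For $r\geq\delta$ this follows from Cauchy--Schwarz and \eqref{eq:temp}.

Let $r<\delta$. The function $\lgrad\psi=L\psi^\oplus$ is even in $z$ and has mean zero on each sphere $\{w,r\text{ fixed}\}$. So \eqref{eq:cosh} holds for it, even with $\cosh-1$ in place of $\cosh$. Hence
\[
|\lgrad P_\delta\psi(X)|\leq(r/\delta)^2\,\E\big[|N_2|\sinh|N_2|\;|\lgrad\psi(\hat X)|\big]\;.
\]
Apply Cauchy--Schwarz with the weight $W$ from Lemma \ref{lem:key}, and use $\Phi(r)(r/\delta)^4\leq\Phi(\delta)$. This gives $\Phi|\lgrad P_\delta\psi|^2\leq C\,\E[e^{-|N_2|}Q(\hat X)]$, which is at most $CP_\delta Q(X)$ by \eqref{eq:gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:landau}]
Let $(f_t)$ be a curve of finite energy with $\cH(f_0)<\infty$ and $\int_0^TD^L(f_t)\dd t<\infty$. Let $U$ be a solution of \eqref{eq:gre} with finite action. We show that the entropy stays finite and that
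\begin{equation}\label{eq:chainL}
\cH(f_t)-\cH(f_s)=\frac12\int_s^t\!\!\int U\cdot\frac{LF}F\dd X\dd\tau\;.
\end{equation}
Let $\mathsf H=L^2(\Phi F\dd X\dd t)$. Then $U/(\Phi F)\in\mathsf H$, and $\varrho_L\in\mathsf H$ by Lemma \ref{lem:L}(iii). Thus $\varrho_LU$ is integrable, and Steps 1 and 2 in the proof of Proposition \ref{prop:chain} apply with $\varrho_L$ in place of $\varrho$. They give
\[
\int\beta_\eps(g_t)-\int\beta_\eps(g_s)=\frac12\int_s^t\!\!\int U\cdot\lgrad P_\delta\psi_\eps\dd X\dd\tau\;.
\]
We have $|\lgrad\psi_\eps|\leq|z\wedge\nabla\log g(v)|+|z\wedge\nabla\log g(v_*)|$. By parts (ii)--(iv) of the lemma, $\lgrad P_\delta\psi_\eps$ is therefore bounded in $\mathsf H$ as $\eps\to0$. It converges pointwise, hence weakly, to $V_\delta:=\lgrad P_\delta\log g=P_\delta(LG/G)$. By parts (i) and (iv), $V_\delta$ is bounded in $\mathsf H$ uniformly in $\delta$. In view of \eqref{eq:Hconv}, it remains to show that $V_\delta\to LF/F$ weakly in $\mathsf H$.

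The functions $\zeta/\Phi$, with $\zeta$ smooth and compactly supported in $(0,T)\times\{z\neq0\}$, are dense in $\mathsf H$. With $\zeta_\delta=P_\delta(F\zeta)/G$ we have
\[
\langle V_\delta,\zeta/\Phi\rangle_{\mathsf H}=\iint\zeta\cdot LG+\iint(\zeta_\delta-\zeta)\cdot LG\;.
\]
Since $G\to F$ in $L^1$, the first term tends to $\iint\zeta\cdot LF=\langle LF/F,\zeta/\Phi\rangle_{\mathsf H}$. By (i), Cauchy--Schwarz and Jensen's inequality, the square of the second term is at most a constant independent of $\delta$ times
\[
\iint\frac{G\,|\zeta_\delta-\zeta|^2}{\Phi_\delta}\leq\int_0^T\!\!\iint F(X)M_\delta(Y-X)\frac{|\zeta(X)-\zeta(Y)|^2}{\Phi_\delta(|z_Y|)}\dd X\dd Y\dd t\;.
\]
The quotient vanishes unless $X$ or $Y$ lies in the support of $\zeta$, where $\Phi_\delta$ is bounded below uniformly in $\delta$. By \eqref{eq:temp} it is thus at most $C_\zeta|X-Y|^2(1+2|X-Y|/\delta)^n$, and the integral is $O(\delta^2)$. This proves \eqref{eq:chainL}.

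Completing the square, we obtain
\[
\cH(f_T)-\cH(f_0)+\frac12\int_0^TD^L(f_t)\dd t+\frac14\int_0^T\!\!\int\frac{|U|^2}{AF}=\frac14\int_0^T\!\!\int\frac{|U+A\,LF|^2}{AF}\;.
\]
So $J_T\geq0$, with equality for H-solutions. If $J_T(f)=0$, then any minimizing sequence of rates converges to $-A\,LF$ in $L^2((AF)^{-1}\dd X\dd t)$. We can pass to the limit in \eqref{eq:gre} because $\lgrad\phi\in\mathsf H$, so $(f_t)$ is an H-solution. The entropy identity is \eqref{eq:chainL} with $U=-A\,LF$.
\end{proof}

\appendix

\section{The exponent $-4$}\label{sec:app}

Under Assumption \ref{ass:B}, Lemma \ref{lem:mom} and the Riesz representation theorem give a dual formula for the action of a curve with finite energy and integrable dissipation:
\begin{equation}\label{eq:dual}
\cA_T(f)=\sup_{\phi\in C_c^\infty((0,T)\times\R^d)}\Big\{-2\int_0^T\!\!\int f\,\partial_t\phi-\frac14\int_0^T\!\!\int_\Omega|\dgrad\phi|^2\Lambda(F,F')B\Big\}\;.
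\end{equation}
We show that, for this form of the action, the exponent $-4$ cannot be lowered uniformly in the dimension.

\begin{proposition}
Let $-d<\gamma<-4$ and $B=r^\gamma$. There is a probability density $f$ with finite energy, entropy and dissipation such that $\int|\dgrad\phi|^2\Lambda(F,F')B\dd\xi=\infty$ for all non-zero $\phi\in C_c^\infty(\R^d)$. Consequently, if the action is defined by \eqref{eq:dual}, then $J_T<0$ for some $T$ and some curve of finite energy and entropy.
\end{proposition}

\begin{proof}
Let $(x_j)_{j\geq1}$ be dense in $\R^d$, and fix $a>0$ with $2a+\gamma+4<0$. Put
\[
u_0=M_1\;,\qquad u_j=\eps_j^aM_{\eps_j}(\cdot-x_j)\;,\qquad f=\sum_{j\geq0}u_j\;,
\]
with $\eps_j\downarrow0$ to be chosen recursively. The normalization of $f$ plays no role. If $\eps_j$ decreases fast enough, then $f$ has finite mass and energy, and by convexity also finite entropy.

Let $f_{<j}=\sum_{i<j}u_i$, $F_j=u_j\otimes f_{<j}+f_{<j}\otimes u_j$ and $\hat F=\sum_{j\geq1}F_j$. Then $F=M_1+\hat F+\sum_{j\geq1}u_j\otimes u_j$. The functions $M_1$ and $u_j\otimes u_j$ are invariant under collisions, and $(s-t)\log(s/t)$ is subadditive. Hence
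\[
D(f)\leq\mathcal J(\hat F):=\int r^\gamma\hat F\log(1+\hat F/M_1)\dd X\leq\sum_{j\geq1}2^{-j}\mathcal J(2^jF_j)\;,
\]
where the last step uses convexity. The function $(1+|v|^2)f_{<j}$ is bounded and integrable, and $-d<\gamma<0$. So $\mathcal J(2^jF_j)\leq C_j\eps_j^a(1+|\log\eps_j|)$ with $C_j$ independent of $\eps_j$. Choosing $\eps_j$ small makes this at most $1$, and then $D(f)<\infty$.

If $\phi\in C_c^\infty(\R^d)$ is not zero, its Hessian is not a multiple of the identity at some point $x$. We have $\Lambda(F,F')\geq u_j\otimes u_j$. Along a subsequence with $x_j\to x$, rescaling, Taylor's formula and Fatou's lemma give
\[
\int|\dgrad\phi|^2\Lambda(F,F')B\dd\xi\geq c_\phi\,\eps_j^{2a+\gamma+4}\longrightarrow\infty\;.
\]

Finally, let $f_t=\lambda_t^{-d}f(\cdot/\lambda_t)$ with $\lambda_t=1+t/T$. The supremum in \eqref{eq:dual} is zero for this curve. Moreover $\cH(f_T)=\cH(f)-d\log2$ and $D(f_t)=\lambda_t^\gamma D(f)\leq D(f)$. Thus $J_T\leq-d\log2+\frac T2D(f)$, which is negative for small $T$.
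\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R.~Alexandre, L.~Desvillettes, C.~Villani and B.~Wennberg. Entropy dissipation and long-range interactions. \emph{Arch. Ration. Mech. Anal.} 152 (2000), 327--355.

\bibitem{BBO} G.~Basile, D.~Benedetto and C.~Orrieri. Variational derivation of the homogeneous Boltzmann equation. arXiv:2604.06919, 2026.

\bibitem{Bob} A.~V.~Bobylev. The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules. \emph{Soviet Sci. Rev. Sect. C Math. Phys. Rev.} 7 (1988), 111--233.

\bibitem{CCL} E.~A.~Carlen, M.~C.~Carvalho and X.~Lu. On strong convergence to equilibrium for the Boltzmann equation with soft potentials. \emph{J. Stat. Phys.} 135 (2009), 681--736.

\bibitem{CDDW} J.~A.~Carrillo, M.~G.~Delgadino, L.~Desvillettes and J.~Wu. The Landau equation as a gradient flow. \emph{Anal. PDE} 17 (2024). arXiv:2007.08591.

\bibitem{CDW} J.~A.~Carrillo, M.~G.~Delgadino and J.~Wu. Boltzmann to Landau from the gradient flow perspective. \emph{Nonlinear Anal.} 219 (2022). arXiv:2107.07252.

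\bibitem{DH} M.~H.~Duong and Z.~He. Gradient flow approach to Landau equation: a cross-product structure. arXiv:2609.07466, 2026.

\bibitem{Erb} M.~Erbar. A gradient flow approach to the Boltzmann equation. \emph{J. Eur. Math. Soc.} 26 (2024). arXiv:1603.00540.

\bibitem{EH} M.~Erbar and Z.~He. A variational approach to a fuzzy Boltzmann equation. \emph{Nonlinearity} 38 (2025), 055019.

\bibitem{GS} N.~Guillen and L.~Silvestre. The Landau equation does not blow up. \emph{Acta Math.} 234 (2025).

\bibitem{IM} K.~It\^o and H.~P.~McKean. \emph{Diffusion Processes and their Sample Paths}. Springer, 1965.

\bibitem{Lu99} X.~Lu. Conservation of energy, entropy identity, and local stability for the spatially homogeneous Boltzmann equation. \emph{J. Stat. Phys.} 96 (1999), 765--796.

\bibitem{LW} X.~Lu and B.~Wennberg. Solutions with increasing energy for the spatially homogeneous Boltzmann equation. \emph{Nonlinear Anal. Real World Appl.} 3 (2002), 243--258.

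\bibitem{PRST} M.~A.~Peletier, R.~Rossi, G.~Savar\'e and O.~Tse. Jump processes as generalized gradient flows. \emph{Calc. Var. Partial Differential Equations} 61 (2022).

\bibitem{TV} G.~Toscani and C.~Villani. Sharp entropy dissipation bounds and explicit rate of trend to equilibrium for the spatially homogeneous Boltzmann equation. \emph{Comm. Math. Phys.} 203 (1999), 667--706.

\bibitem{Vil98} C.~Villani. On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations. \emph{Arch. Ration. Mech. Anal.} 143 (1998), 273--307.

\end{thebibliography}

\end{document}
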